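# Measure sofic entropy depends on the sofic approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a mixing probability-measure-preserving action of the free group $F_2$ whose sofic entropy takes every value in $[0,\infty]$ as the sofic approximation varies. We also construct a free mixing action with a finite generating partition that has two different positive sofic entropies along two residual chains of normal subgroups. The actions are algebraic, and their topological and measure entropies agree along these approximations. The construction also disproves the Lück approximation conjecture in every positive characteristic, already for free groups.

## 1. Introduction

### Previous results

Sofic entropy was introduced by Bowen [B1] and extended by Kerr and Li [KL]. Its definition uses a sofic approximation $\Sigma$ of the acting group. It has long been known that the entropy can be $-\infty$ for one approximation and non-negative for another; see [B2, §4.1] and Carderi [Ca, Theorem 3.12]. In such examples one of the approximations does not model the action at all.

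Airey, Bowen and Lin [ABL] gave the first non-degenerate example. It is a mixing subshift of finite type over a free product of $d$ copies of $\mathbb Z/k$, for suitable large $k$ and $d$, with two different positive *topological* sofic entropies. Li and Liu [LL] recently proved the analogous statement for sofic mean dimension over $F_2$.

Neither result concerns measure entropy. Whether a measure-preserving action can have two different non-negative sofic entropies is asked in [ABL, Remark 2] and in [B2, §4.1]. The latter also raises the possibility that measure sofic entropy equals Rokhlin entropy whenever it is not $-\infty$. To my knowledge, both questions have remained open.

### New results

In the four statements below, $p$ is any prime and
$$\Gamma=\Gamma_1*\Gamma_2,\qquad \Gamma_1,\Gamma_2\text{ finitely generated and residually finite},\quad |\Gamma_1|\ge3,\ |\Gamma_2|\ge2. \tag{1}$$
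This includes the free groups $F_r$ for $2\le r<\infty$, the group $\mathrm{PSL}_2(\mathbb Z)$, and the groups used in [ABL].

We write $\mu_Y$ for the Haar probability measure of a compact group $Y$. Measure and topological sofic entropy are denoted by $h_\Sigma$ and $h^{\rm top}_\Sigma$. A *residual chain* is a decreasing sequence of finite-index normal subgroups with trivial intersection. Its quotients form a sofic approximation.

**Theorem A.** There is an action of $\Gamma$ by automorphisms of a compact metrizable abelian group $\mathbf Y$, mixing for $\mu_{\mathbf Y}$, with the following property. For every $t\in[0,\infty]$ there is a sofic approximation $\Sigma$ such that
$$h_\Sigma(\mu_{\mathbf Y})=h^{\rm top}_\Sigma(\mathbf Y)=t.$$

**Theorem B.** Let $0<\varepsilon<1$. There are a nonzero finite $\mathbb F_p$-vector space $A$, a closed shift-invariant subspace $Y\subset A^\Gamma$ with $\mu_Y$ mixing, and residual chains $\Sigma_0,\Sigma_1$ such that
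$$h_{\Sigma_0}(\mu_Y)=h^{\rm top}_{\Sigma_0}(Y)=0,\qquad h_{\Sigma_1}(\mu_Y)=h^{\rm top}_{\Sigma_1}(Y)\ge(1-\varepsilon)\log|A|.$$

No subshift of $A^\Gamma$ has entropy above $\log|A|$, so this gap is asymptotically the largest possible.

**Corollary C.** The subshift $Y'=Y\times\mathbb F_p^\Gamma$ is essentially free and mixing for its Haar measure, and
$$0<h_{\Sigma_0}(\mu_{Y'})=h^{\rm top}_{\Sigma_0}(Y')<h_{\Sigma_1}(\mu_{Y'})=h^{\rm top}_{\Sigma_1}(Y')<\infty .$$
In particular, its $\Sigma_0$-entropy is positive and strictly smaller than its Rokhlin entropy.

This answers both questions above. Since Haar measure has full support, it also implies Theorem 1.1 of [ABL]. We do not claim that $Y$ is of finite type.

The Lück approximation conjecture asserts, in part, that the normalized kernel dimensions of a matrix over a group algebra converge along every residual chain, to a limit independent of the chain. This is true in characteristic zero [J]. In positive characteristic it is known for amenable groups, and there are results for special chains in other groups; see [JS, Conjecture 2].

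**Theorem D.** Let $0<\varepsilon<1$. There is an $\ell\times\ell'$ matrix $\alpha$ over $\mathbb F_p[\Gamma]$, with $\ell\ge1$, such that
$$\frac{1}{[\Gamma:N]}\dim_{\mathbb F_p}\ker\Big(\mathbb F_p[\Gamma/N]^{\ell}\xrightarrow{\ \cdot\,\alpha\ }\mathbb F_p[\Gamma/N]^{\ell'}\Big)$$
tends to $0$ along one residual chain, and to a limit at least $(1-\varepsilon)\ell$ along another.

### Method and credits

We define a linear system on a free product of finite groups, with at least as many equations as unknowns. Along a suitable chain it has few solutions. We then embed the free product in a larger matrix group, where all the equations follow from a much smaller set of auxiliary equations. Finite quotients coming from the larger group therefore carry many solutions. This is done in §3.

In §4 we extract a single mixing measure that is modelled on both chains. In §§5–6 we transfer the construction to all groups (1).

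The system is a Tanner code [Ta]. Several ingredients have precedents:

- Low-degree codes on coset geometries of matrix groups appear in [DLZ]; see also [KT].
- High-rate codes with low degree on many subspaces go back to lifted codes [GKS].
- The filtration argument for $p$-groups in §3.4 is standard; compare [BLLS].
- Kernel counts are used to compute sofic entropy in [GS], and local limits of Haar measures are studied in [Ha].
- Interpolation by disjoint unions is noted in [ABL, Remark 1].

## 2. Sofic entropy of linear subshifts

In this section $\Gamma$ is any countably infinite group. The shift action is $(gx)(h)=x(g^{-1}h)$.

All our sofic approximations are sequences $\Sigma=(V_n)$ of finite right $\Gamma$-sets in which each $g\neq1$ has $o(|V_n|)$ fixed points. In the usual notation, $\sigma_n(g)v=vg^{-1}$. For a function $x$ on a finite right $\Gamma$-set $V$, put
$$(\Pi_vx)(g)=x(vg),\qquad P_x=\frac1{|V|}\sum_{v\in V}\delta_{\Pi_vx}.$$
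Since $g^{-1}\Pi_vx=\Pi_{vg}x$, the measure $P_x$ is shift-invariant.

Let $\mathbb A=\prod_{j\ge1}A_j$ with each $A_j$ finite, and let $\pi_J$ be the projection to the first $J$ factors. The sofic entropy of an invariant probability measure $\nu$ on $\mathbb A^\Gamma$ is
$$h_\Sigma(\nu)=\sup_J\ \inf_{\mathcal O\ni\nu}\ \limsup_{n}\frac1{|V_n|}\log\big|\pi_J\{x\in\mathbb A^{V_n}:P_x\in\mathcal O\}\big|, \tag{2}$$
where $\mathcal O$ ranges over weak\* open neighbourhoods of $\nu$.

For finite $\mathbb A$ this is Bowen's definition. In general it is the covering-number formula [Au, §3] for Kerr–Li entropy. To see this, give $\mathbb A$ the metric $2^{-\min\{j:a_j\ne b_j\}}$ and average it over $V_n$. Points with the same $\pi_J$-image are within distance $2^{-J}$. Conversely, the $\pi_J$-image of a $\delta$-ball lies in a Hamming ball of relative radius $2^J\delta$, whose exponential growth rate tends to $0$ with $\delta$.

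For topological entropy we need only the variational principle [KL, Theorem 6.1]: $h_\Sigma^{\rm top}(Y)$ is the supremum of $h_\Sigma(\nu)$ over invariant probability measures $\nu$ on $Y$.

Let $A$ be a finite $\mathbb F_p$-vector space. A *linear subshift* is a closed invariant subspace $X\subset A^\Gamma$. It has *finite type* if
$$X=\{x:\psi(g^{-1}x)=0\text{ for all }g\}$$
for a continuous linear map $\psi$ from $A^\Gamma$ to a finite vector space $B$. In that case define $\psi_V:A^V\to B^V$ by $(\psi_Vx)(v)=\psi(\Pi_vx)$, and put
$$X(V)=\{x\in A^V:\Pi_vx\in X\text{ for all }v\}=\ker\psi_V,\qquad \rho_X(V)=\frac{\log|X(V)|}{|V|}.$$
For a finite-index normal subgroup $N$, we identify $X(\Gamma/N)$ with the set of $N$-fixed points of $X$.

Call a linear subshift $Y$ *mixing* if every nontrivial character of $Y$ has finite stabilizer. Then $\mu_Y$ is mixing, by orthogonality of characters.

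Say that subspaces $D_n\subset A^{V_n}$ *model* $Y$ if, for $x$ uniformly distributed in $D_n$, the law of $\Pi_vx$ converges weak\* to $\mu_Y$, uniformly in $v\in V_n$.

**Lemma 2.1.** For $j\ge1$, let $Y_j\subset X_j\subset A_j^\Gamma$ be linear subshifts, with $Y_j$ mixing and $X_j$ of finite type. We allow $A_j=0$. Suppose that for each $j$ there are subspaces $D_{j,n}\subset A_j^{V_n}$ that model $Y_j$ and satisfy
$$\lim_n\frac{\log|D_{j,n}|}{|V_n|}=\lim_n\rho_{X_j}(V_n)=\theta_j .$$
Then Haar measure on $\mathbf Y=\prod_jY_j$ is mixing, and
$$h_\Sigma(\mu_{\mathbf Y})=h^{\rm top}_\Sigma(\mathbf Y)=\sum_j\theta_j.$$

*Proof.* A product of mixing actions is mixing.

*Upper bound.* Let $\nu$ be any invariant probability measure on $\mathbf Y$. Fix $J$ and $0<\delta<1/2$, and let $\psi$, with values in $B$, define $\prod_{j\le J}X_j$. The set
$$\mathcal O=\{\nu':\nu'(\psi\circ\pi_J\ne0)<\delta\}$$
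is an open neighbourhood of $\nu$. If $P_x\in\mathcal O$, then $\psi_{V_n}(\pi_Jx)$ has fewer than $\delta|V_n|$ nonzero entries. So the number of possibilities for $\pi_Jx$ is at most
$$\exp\big((H(\delta)+\delta\log|B|)|V_n|\big)\prod_{j\le J}|X_j(V_n)|,$$
where $H$ is the binary entropy function. Letting $\delta\to0$ in (2) gives $h_\Sigma(\nu)\le\sum_j\theta_j$.

*Lower bound.* Let $x$ be Haar distributed in $\prod_jD_{j,n}$. Then $\mathbb E P_x\to\mu_{\mathbf Y}$. Any limit point of the laws of $P_x$ is therefore a probability measure on the invariant measures, with barycentre $\mu_{\mathbf Y}$. Since $\mu_{\mathbf Y}$ is ergodic, this limit point is the point mass at $\mu_{\mathbf Y}$.

Hence, for every neighbourhood $\mathcal O$ of $\mu_{\mathbf Y}$, we have $P_x\in\mathcal O$ with probability at least $1/2$ for large $n$. The set counted in (2) then has at least $\frac12\prod_{j\le J}|D_{j,n}|$ elements. Thus $h_\Sigma(\mu_{\mathbf Y})\ge\sum_j\theta_j$, and the variational principle finishes the proof. ∎

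## 3. A linear system with two different solution densities

**Proposition 3.1.** Let $p$ be prime and $0<\varepsilon<1$. There are a nontrivial finitely generated free group $F$, a nonzero finite $\mathbb F_p$-vector space $A$, a linear subshift of finite type $X\subset A^F$, and residual chains $(K_n^0)$, $(K_n^1)$ of $p$-power index in $F$, such that
$$K_n^0\le K_n^1,\qquad \rho_X(F/K_n^1)\ge(1-\varepsilon)\log|A|,\qquad \rho_X(F/K_n^0)\to0.$$

### 3.1. Two finite codes

Choose the following integers in order:
$$m=2000,\qquad s\ge\frac{500^2\,m}{4\varepsilon},\qquad d=(m-1)s,\qquad q\text{ a power of }p\text{ with }q\ge2^d\,d!\,.$$

Every function $\mathbb F_q^r\to\mathbb F_q$ is represented by a unique *reduced* polynomial, one whose exponents are all at most $q-1$. The *degree* of the function is the total degree of this polynomial. Reducing a polynomial does not increase its degree. Hence precomposing a function with an affine map does not increase its degree.

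**The first code.** Let $E_1,\dots,E_m$ be copies of $\mathbb F_q^s$, and put
$$E=E_1\oplus\dots\oplus E_m,\qquad U=\{(e_1,\dots,e_m)\in E: e_1+\dots+e_m=0\text{ in }\mathbb F_q^s\}.$$
Then $\dim U=d$, and every nonzero element of $U$ has at least two nonzero components.

Let $C_U$ be the space of functions $U\to\mathbb F_q$ of degree at most $(d-1)(q-1)$. It is translation invariant. The reduced monomials outside $C_U$ are those with exponents $q-1-f_i$, where $f_i\ge0$ and $\sum_{i=1}^d f_i\le q-2$. Therefore
$$\operatorname{codim}C_U=\binom{q-2+d}{d}\ge\frac{(q/2)^d}{d!}\ge q^{d-1}. \tag{3}$$

**The second code.** Let $\mathfrak s\cong\mathbb F_q^3$ be the space of $2\times2$ matrices over $\mathbb F_q$ with trace zero.

**Lemma 3.2.** There is a translation-invariant space $C_Z$ of functions $\mathfrak s^s\to\mathbb F_q$ such that:

1. $\operatorname{codim}C_Z\le(\varepsilon/m)\,|\mathfrak s^s|$.
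2. For all $f\in C_Z$ and $M\in\mathfrak s$, the function $(t_1,\dots,t_s)\mapsto f(t_1M,\dots,t_sM)$ has degree at most $(1-2/m)s(q-1)$.

*Proof.* Fix linear coordinates on $\mathfrak s$. Call a reduced monomial on $\mathfrak s$ *low* if each of its three exponents is at most $(q-1)/6$. The span of the low monomials is translation invariant. The proportion of reduced monomials that are low is at least $6^{-3}>2/500$.

The products $f_1(y_1)\cdots f_s(y_s)$ of reduced monomials form a basis of the functions on $\mathfrak s^s$. Let $C_Z$ be spanned by the products with at least $s/500$ low factors. It is translation invariant.

In a uniformly random basis element, the number of low factors is binomial, with mean at least $2s/500$ and variance at most $s/4$. By Chebyshev's inequality, the proportion of basis elements omitted from $C_Z$ is at most $500^2/(4s)\le\varepsilon/m$. This proves part 1.

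On the line $\{tM\}$, a low monomial has degree at most $(q-1)/2$, and every function has degree at most $q-1$. So the degree in part 2 is at most
$$s(q-1)-\frac{s}{500}\cdot\frac{q-1}{2}=\Big(1-\frac2m\Big)s(q-1).\qquad∎$$

### 3.2. The subshift

Let $\Delta$ be the free product of $q$ copies $U_a$ of the additive group $U$, indexed by $a\in\mathbb F_q$. Write $u_a\in U_a$ for the copy of $u\in U$. Define the linear subshift of finite type
$$X=\big\{x\in\mathbb F_q^\Delta:\ (u\mapsto x(gu_a))\in C_U\ \text{ for all }g\in\Delta,\ a\in\mathbb F_q\big\}.$$
For a finite right $\Delta$-set $V$, put $\kappa(V)=\dim_{\mathbb F_q}X(V)/|V|$.

### 3.3. A chain with many solutions

Let $R$ be the tensor algebra of $E$ over $\mathbb F_q$, modulo the two-sided ideal generated by the spaces $E_i\otimes E_i$. It is graded, with
$$R_n=\bigoplus_{i_1\ne i_2,\ \dots,\ i_{n-1}\ne i_n}E_{i_1}\otimes\dots\otimes E_{i_n}.$$
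For $n\ge1$, let
$$G_n=1+\mathrm{Mat}_2(\mathbb F_q)\otimes(R_{>0}/R_{>n}).$$
This is a finite $p$-group under multiplication.

For $a\in\mathbb F_q$, put
$$M_a=\begin{pmatrix}1\\a\end{pmatrix}\begin{pmatrix}a&-1\end{pmatrix}\in\mathfrak s.$$
Then
$$M_{a_1}\cdots M_{a_n}=\prod_{j=1}^{n-1}(a_j-a_{j+1})\cdot\begin{pmatrix}1\\a_1\end{pmatrix}\begin{pmatrix}a_n&-1\end{pmatrix}. \tag{4}$$
In particular $M_a^2=0$, so $\gamma_a(e)=1+M_a\otimes e$ defines a homomorphism from the additive group $E$ to $G_n$.

Define a homomorphism $\Delta\to G_n$ by $u_a\mapsto\gamma_a(u)$, and let $K_n^1$ be its kernel. These kernels decrease with $n$.

**Lemma 3.3.** $\bigcap_nK_n^1=\{1\}$, and $K_1^1\cap U_a=\{1\}$ for every $a$.

*Proof.* A nontrivial element of $\Delta$ has the form $u^{(1)}_{a_1}\cdots u^{(n)}_{a_n}$, with $u^{(j)}\ne0$ and $a_j\ne a_{j+1}$. The degree-$n$ part of its image in $G_n$ is
$$M_{a_1}\cdots M_{a_n}\otimes u^{(1)}\cdots u^{(n)}.$$
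The first factor is nonzero by (4).

Each $u^{(j)}$ has at least two nonzero components. So we can successively choose indices $i_j\neq i_{j-1}$ for which the $E_{i_j}$-component of $u^{(j)}$ is nonzero. Then $u^{(1)}\cdots u^{(n)}$ has a nonzero component in $E_{i_1}\otimes\dots\otimes E_{i_n}$. The element therefore lies outside $K_n^1$. The case $n=1$ gives the second assertion. ∎

**Lemma 3.4.** $\kappa(\Delta/K_n^1)\ge1-\varepsilon$ for every $n\geq 1$.

*Proof.* As a right $\Delta$-set, $G_n$ is a disjoint union of copies of $\Delta/K_n^1$. It therefore suffices to show that $\kappa(G_n)\ge1-\varepsilon$.

Since $E_iE_i=0$ in $R$, the set $Z_i=1+\mathfrak s\otimes E_i$ is a subgroup of $G_n$. It is isomorphic to the additive group $\mathfrak s\otimes E_i=\mathfrak s^s$. Let $\widetilde X_n$ be the space of functions $x:G_n\to\mathbb F_q$ such that, for all $g\in G_n$ and $1\le i\le m$,
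$$\big(\mathfrak s\otimes E_i\ni y\mapsto x(g(1+y))\big)\in C_Z. \tag{5}$$
Because $C_Z$ is translation invariant, it is enough to impose (5) for one $g$ in each left coset of $Z_i$. By Lemma 3.2(1), each $i$ imposes at most $(\varepsilon/m)|G_n|$ linear conditions. Hence
$$\dim\widetilde X_n\ge(1-\varepsilon)|G_n|.$$

We claim that $\widetilde X_n\subset X(G_n)$. Fix $x\in\widetilde X_n$, $g\in G_n$ and $a\in\mathbb F_q$, and define
$$f:E\to\mathbb F_q,\qquad f(e)=x(g\gamma_a(e)).$$
Fix $i$, and write $e=e'+e_i$ with $e_i\in E_i$ and $e'\in\bigoplus_{j\ne i}E_j$. Then
$$f(e'+e_i)=x\big(g\gamma_a(e')\,(1+M_a\otimes e_i)\big).$$
By (5) and Lemma 3.2(2), for each fixed $e'$ this has degree at most $(1-2/m)s(q-1)$ in $e_i$.

Expand the reduced polynomial of $f$ in monomials in $e_i$. The coefficient of any monomial of larger degree is a reduced polynomial in $e'$ that vanishes everywhere, so it is zero. Thus every monomial of $f$ has degree at most $(1-2/m)s(q-1)$ in the variables of $E_i$. Summing over $i$ gives
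$$\deg f\le(m-2)s(q-1)\le(d-1)(q-1).$$
Therefore $f|_U\in C_U$, which proves the claim. ∎

### 3.4. A chain with few solutions

**Lemma 3.5.** There is a decreasing sequence of normal subgroups $K_n^0\le K_n^1$ of $\Delta$, each of $p$-power index, such that $\kappa(\Delta/K_n^0)\to0$.

*Proof.* Let $C_U^\perp$ be the annihilator of $C_U$ for the standard bilinear form on $\mathbb F_q^U$. For a finite-dimensional left $\mathbb F_q[\Delta]$-module $W$, put
$$\mathcal K(W)=\Big\{w\in W:\ \sum_{u\in U}c(u)\,u_aw=0\ \text{ for all }c\in C_U^\perp,\ a\in\mathbb F_q\Big\}.$$
If $W'$ is a submodule, the natural map $\mathcal K(W)\to\mathcal K(W/W')$ has kernel $\mathcal K(W')$. Hence
$$\dim\mathcal K(W)\le\dim\mathcal K(W')+\dim\mathcal K(W/W'). \tag{6}$$
For a finite quotient $Q$ of $\Delta$, the regular representation $\mathbb F_q^Q$, with action $(hx)(g)=x(gh)$, satisfies $\mathcal K(\mathbb F_q^Q)=X(Q)$.

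*Step 1: a module with $\mathcal K(W)=0$.* Let $W=\mathbb F_q^U$, and partition its $q^d$ coordinates into $q$ blocks of size $q^{d-1}$, indexed by $a\in\mathbb F_q$. By (3), there is $h_a\in GL(W)$ such that every vector in $h_aC_U$ vanishes on the $a$-th block.

Let $U_a$ act on $W$ by the translation action of $U$ conjugated by $h_a$. This defines an action of the free product $\Delta$. Since $C_U$ is translation invariant, the equations indexed by $a$ define exactly $h_aC_U$. So
$$\mathcal K(W)=\bigcap_ah_aC_U=0.$$

*Step 2: deformation to $p$-groups.* Fix an $\mathbb F_p$-basis of each $U_a$. If a basis element acts on $W$ by $1+T$, let it act on $W[\tau]=W\otimes\mathbb F_q[\tau]$ by $1+\tau T$. For fixed $a$ these operators commute. Their $p$-th powers are the identity, because $T^p=(1+T)^p-1=0$. They therefore define an action of $\Delta$ on $W[\tau]$.

Put $W_n=W[\tau]/\tau^nW[\tau]$. The action on $W_n$ is trivial modulo $\tau$, so the image of $\Delta$ in $GL(W_n)$ is a finite $p$-group.

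The equations defining $\mathcal K$ form a matrix over $\mathbb F_q[\tau]$ with $q^d$ columns. By Step 1 it is injective at $\tau=1$, so it has a nonzero $q^d\times q^d$ minor $b(\tau)$. Let $c$ be the order of vanishing of $b$ at $0$. Multiplying by the adjugate matrix shows that $b(\tau)$ annihilates $\mathcal K(W_n)$, and hence so does $\tau^c$. Therefore
$$\frac{\dim\mathcal K(W_n)}{\dim W_n}\le\frac cn. \tag{7}$$

*Step 3: regular representations.* Let
$$K_n^0=K_n^1\cap\ker(\Delta\to GL(W_n)).$$
These subgroups decrease with $n$, and $Q=\Delta/K_n^0$ is a finite $p$-group. Consider the $Q$-module $\mathbb F_q^Q\otimes W_n$. It is a direct sum of $\dim W_n$ copies of the regular representation.

On the other hand, every composition factor of $\mathbb F_q^Q$ is trivial, because $Q$ is a $p$-group. So the tensor product has a filtration with $|Q|$ successive quotients, each isomorphic to $W_n$. By (6),
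$$\dim W_n\cdot\dim X(Q)\le|Q|\dim\mathcal K(W_n).$$
Now (7) gives $\kappa(Q)\le c/n$. ∎

### 3.5. Proof of Proposition 3.1

Put $F=K_1^1$. It is a finite-index normal subgroup of the infinite group $\Delta$, and it meets every $U_a$ trivially. By the Kurosh subgroup theorem it is free, and its rank is finite and nonzero.

Write $\Delta=\bigsqcup_{t\in\mathcal T}Ft$ and put $A=\mathbb F_q^{\mathcal T}$. The map $x\mapsto\big(f\mapsto(x(ft))_{t\in \mathcal T}\big)$ identifies $X$, equivariantly for $F$, with a linear subshift of finite type in $A^F$.

If $K\le F$ is normal and of finite index in $\Delta$, counting $K$-fixed points gives
$$\rho_X(F/K)=\kappa(\Delta/K)\log|A|.$$
Lemmas 3.3–3.5 complete the proof. ∎

## 4. A mixing measure modelled on both chains

Keep the notation of Proposition 3.1.

**Proposition 4.1.** After passing to a subsequence of the indices $n$, there are a number $\theta\ge(1-\varepsilon)\log|A|$, a mixing linear subshift $Y_*\subset X$, and $F$-invariant subspaces $D_n\subset X(F/K_n^1)\subset X$ such that
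$$\rho_X(F/K_n^1)\to\theta,\qquad \frac{\log|D_n|}{[F:K_n^1]}\to\theta,\qquad \mu_{D_n}\to\mu_{Y_*}\ \text{ weak}^*.$$

*Proof.* Put $Q_n=F/K_n^1$. Let $\mathcal M$ be the countable space of continuous linear maps $\phi:A^F\to\mathbb F_p$, with the action $(h\phi)(x)=\phi(h^{-1}x)$. This is the character group of $A^F$. For $\phi\in\mathcal M$, define
$$T_{n,\phi}:X(Q_n)\to\mathbb F_p^{Q_n},\qquad (T_{n,\phi}x)(gK_n^1)=\phi(g^{-1}x).$$
Then
$$(T_{n,h\phi}x)(v)=(T_{n,\phi}x)(vh). \tag{8}$$

By a diagonal argument, pass to a subsequence along which $\rho_X(Q_n)$ converges, say to $\theta$, and along which
$$r(\phi)=\lim_n\frac{\operatorname{rank}T_{n,\phi}}{|Q_n|}$$
exists for every $\phi$. The function $r$ is subadditive, and it is $F$-invariant by (8). So $\mathcal M_0=\{\phi:r(\phi)=0\}$ is an invariant subspace. Define
$$Y_*=\{x\in A^F:\phi(x)=0\text{ for all }\phi\in\mathcal M_0\}.$$
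Every functional vanishing on $X$ belongs to $\mathcal M_0$, so $Y_*\subset X$. By Pontryagin duality, the functionals vanishing on $Y_*$ are exactly those in $\mathcal M_0$, and the character group of $Y_*$ is $\mathcal M/\mathcal M_0$.

*Mixing.* Suppose that distinct elements $h_1,\dots,h_L\in F$ fix the class of $\phi$ in $\mathcal M/\mathcal M_0$. The common kernel of the maps $T_{n,\phi-h_i\phi}$ has codimension $o(|Q_n|)$ in $X(Q_n)$. For $x$ in this kernel, (8) shows that $T_{n,\phi}x$ is invariant under right translation by each $h_i$.

For large $n$, the images of the $h_i$ generate a subgroup of $Q_n$ of order at least $L$. The functions invariant under this subgroup form a space of dimension at most $|Q_n|/L$. Hence $r(\phi)\le1/L$. A class with infinite stabilizer is therefore zero, so $Y_*$ is mixing.

*The subspaces.* Enumerate $\mathcal M_0$ as $\phi_1,\phi_2,\dots$. Choose $i_n\to\infty$ slowly enough that
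$$\sum_{i\le i_n}\operatorname{rank}T_{n,\phi_i}=o(|Q_n|),$$
and let $D_n=\bigcap_{i\le i_n}\ker T_{n,\phi_i}$. This subspace is $F$-invariant and has codimension $o(|Q_n|)$ in $X(Q_n)$. Thus $\log|D_n|/|Q_n|\to\theta$.

If $\phi\in\mathcal M_0$, then $\phi$ vanishes on $D_n$ for all large $n$. If $\phi\notin\mathcal M_0$, the rank of $T_{n,\phi}$ eventually exceeds the codimension of $D_n$. Then $T_{n,\phi}$ does not vanish on $D_n$, and by invariance of $D_n$ neither does $\phi$.

Each Fourier coefficient of $\mu_{D_n}$ is therefore eventually equal to that of $\mu_{Y_*}$. This proves the weak\* convergence. ∎

Since $K_n^0\le K_n^1$, the spaces $D_n$ model $Y_*$ along both chains. Lemma 2.1 thus already proves Theorem B for the free group $F$, with chains of $p$-power index. It remains to reach all groups (1) and all values of the entropy.

## 5. Prescribing finite quotients of subgroups

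From now on $\Gamma$ is as in (1).

We use two results on small cancellation over free products, with terminology as in [LS, §V.9]. Length means the number of syllables. Let $\Phi$ be a free product of finitely many groups. Let $\mathcal R\subset\Phi$ be a finite set of cyclically reduced words of length greater than $6$ whose symmetrization satisfies $C'(1/6)$.

**(S1)** [LS, Theorem V.9.3]. The normal form of every nontrivial element of the normal closure $\langle\!\langle\mathcal R\rangle\!\rangle$ contains, as a subword, more than half of a cyclic permutation of some $r^{\pm1}$ with $r\in\mathcal R$. In particular, the free factors embed in $\Phi/\langle\!\langle\mathcal R\rangle\!\rangle$.

**(S2)** (Einstein and Ng [EN, Theorem 1.1].) If the free factors are finitely generated and residually finite, then $\Phi/\langle\!\langle\mathcal R\rangle\!\rangle$ is residually finite.

**Lemma 5.1.** Let $F$ be a finitely generated free group. There are embeddings $\iota_j:F\to\Gamma$, for $j\ge1$, with the following property. For every $J$ and every finite $S\subset\Gamma$ there is a finite set $T\subset F\setminus\{1\}$ such that, whenever $K_1,\dots,K_J$ are finite-index normal subgroups of $F$ disjoint from $T$, some finite-index normal subgroup $N$ of $\Gamma$ satisfies:

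1. $\iota_j^{-1}(N)=K_j$ for $j\le J$;
2. $S\cap N\subset\{1\}$;
3. $S\cap\iota_j(F)N\subset\iota_j(F)$ for $j\le J$.

*Proof.* Choose distinct nontrivial elements $a_1,a_2\in\Gamma_1$ and a nontrivial element $b\in\Gamma_2$. For $i\ge1$, put
$$w_i=\prod_{l=1}^{100}\big((a_1b)^{100i+l}a_2b\big).$$
Let $x_1,\dots,x_k$ be a basis of $F$, and define $\iota_j(x_l)=w_{(j-1)k+l}$.

Let $H_j=F\times\langle z_j\rangle$, where $z_j$ has order $2$. Let $\mathbf K=(K_1,\dots,K_J)$ be normal subgroups of $F$, not necessarily of finite index, that contain no $x_l$. Put
$$\Phi(\mathbf K)=\Gamma_1*\Gamma_2*(H_1/K_1)*\dots*(H_J/K_J).$$
Let $B(\mathbf K)$ be its quotient by the relators $\iota_j(x_l)\,x_{l,j}^{-1}$, where $x_{l,j}$ is the image of $x_l$ in $H_j/K_j$. Denote the relator containing $w_i$ by $r_i$.

*The relators satisfy $C'(1/6)$.* A subword of $w_i$ with three occurrences of $a_2$ contains a word
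$$a_2b(a_1b)^ea_2b(a_1b)^{e+1}a_2.$$
This word occurs in only one position among all the cyclic words $r_{i'}^{\pm1}$. Indeed, the exponents determine $i'$ and the position, and they increase along $w_{i'}$ but decrease along $w_{i'}^{-1}$.

Delete the two end syllables of a piece of $r_i^{\pm1}$, and delete its $H_j/K_j$-syllable if it has one. What remains is at most two subwords of $w_i^{\pm1}$, each meeting at most two of the positions of $a_2$. So the piece has length at most $12(100i+101)+3\le2415\,i$. Since $|r_i|>20000\,i$, condition $C'(1/6)$ holds.

*The case where all $K_j$ are trivial.* Denote this tuple by $\mathbf 1$. Eliminating the generators $x_{l,j}$ gives
$$B(\mathbf 1)=\langle\Gamma,z_1,\dots,z_J\mid z_j^2=1,\ [z_j,\iota_j(F)]=1\rangle.$$
By (S1), the map $F\to H_j\to B(\mathbf 1)$ is injective. It factors through $\iota_j$, so $\iota_j$ is injective.

Killing all the $z_j$ shows that $\Gamma$ embeds in $B(\mathbf1)$. Killing all of them except $z_j$ gives the amalgam $\Gamma*_{F}H_j$. In this amalgam, $[g,z_j]\ne1$ for $g\in\Gamma\setminus\iota_j(F)$, by the normal form theorem. So the following finitely many elements are nontrivial in $B(\mathbf1)$:
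$$g\quad(g\in S\setminus\{1\}),\qquad\quad [g,z_j]\quad(j\le J,\ g\in S\setminus\iota_j(F)). \tag{9}$$

*Choice of $T$.* Represent each element of (9) by a word of minimal length in $\Phi(\mathbf1)$. By minimality, none of these words contains more than half of a cyclic permutation of any $r_i^{\pm1}$.

Let $\Omega_j\subset H_j$ be the finite set consisting of $1$, the elements $x_l^{\pm1}$, and the $H_j$-syllables of these words. Put
$$T=\bigcup_{j\le J}(\Omega_j^{-1}\Omega_j\cap F)\setminus\{1\}.$$
If each $K_j$ avoids $T$, then $H_j\to H_j/K_j$ is injective on $\Omega_j$. The chosen words therefore remain nontrivial normal forms in $\Phi(\mathbf K)$, and still contain no subword of the kind described in (S1). So the elements (9) are nontrivial in $B(\mathbf K)$.

*Choice of $N$.* Suppose in addition that the $K_j$ have finite index. By (S1) and (S2), there is a homomorphism $\beta$ from $B(\mathbf K)$ to a finite group that is injective on each finite group $H_j/K_j$ and kills no element of (9). Let $N$ be the kernel of the resulting homomorphism on $\Gamma$.

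Properties 1 and 2 are immediate. If $g\in S\cap\iota_j(F)N$, then $\beta(g)$ commutes with $\beta(z_j)$, which forces $g\in\iota_j(F)$. This is property 3. ∎

## 6. Proofs of the main results

Take $F,A,X,K_n^0,K_n^1,Y_*,D_n,\theta$ from Propositions 3.1 and 4.1, and the embeddings $\iota_j$ from Lemma 5.1.

Choose finite sets $S_n$ increasing to $\Gamma$. Let $T_n$ be the set given by Lemma 5.1 for $J=n$ and $S=S_n$. Passing to a further subsequence of $(K_n^0,K_n^1,D_n)$, we may assume that $K_n^1\cap T_n=\emptyset$. Then also $K_n^0\cap T_n=\emptyset$.

### Coinduced subshifts

Define
$$X_j=\{x\in A^\Gamma:\ (f\mapsto x(g\,\iota_j(f)))\in X\text{ for all }g\in\Gamma\}.$$
This is a linear subshift of finite type. Define $Y_j\subset X_j$ in the same way, with $Y_*$ in place of $X$.

A choice of coset representatives identifies $Y_j$ with a product of copies of $Y_*$ indexed by $\Gamma/\iota_j(F)$. The group $\Gamma$ permutes the factors, and the stabilizer of a coset acts on its factor as $F$ acts on $Y_*$.

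A nontrivial character of $Y_j$ involves a finite nonempty set of factors. Its stabilizer has a finite-index subgroup that preserves each of these factors and fixes the nontrivial character of $Y_*$ on it. That subgroup is finite, because $Y_*$ is mixing. Hence $Y_j$ is mixing.

**Lemma 6.1.** Fix $j\ge1$ and $e\in\{0,1\}$. Let $N_n$ be finite-index normal subgroups of $\Gamma$ such that, for all large $n$,
$$\iota_j^{-1}(N_n)=K_n^e,\qquad S_n\cap\iota_j(F)N_n\subset\iota_j(F).$$
Put $V_n=\Gamma/N_n$. Then there are subspaces $D_{j,n}\subset A^{V_n}$ that model $Y_j$ and satisfy
$$\lim_n\frac{\log|D_{j,n}|}{|V_n|}=\lim_n\rho_{X_j}(V_n)=e\theta.$$

*Proof.* Take $n$ large. As a right $F$-set via $\iota_j$, the set $V_n$ is a disjoint union of copies of $F/K_n^e$. Hence
$$\rho_{X_j}(V_n)=\rho_X(F/K_n^e)\to e\theta.$$

Put
$$D_{j,n}=\{x\in A^{V_n}:\ (f\mapsto x(v\,\iota_j(f)))\in D_n\text{ for all }v\in V_n\}.$$
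The space $D_n$ is $F$-invariant, and its elements are fixed by $K_n^e\le K_n^1$. So $D_{j,n}$ is a direct sum of copies of $D_n$, one for each $F$-orbit. Therefore
$$\frac{\log|D_{j,n}|}{|V_n|}=\frac{\log|D_n|}{[F:K_n^e]}.$$
For $e=1$ this tends to $\theta$. For $e=0$ it lies between $0$ and $\rho_X(F/K_n^0)$, so it tends to $0$.

Finally, let $g_1,\dots,g_r$ lie in distinct left cosets of $\iota_j(F)$. For large $n$, all the elements $g_a^{-1}g_b$ lie in $S_n$. Then, for every $v\in V_n$, the points $vg_1,\dots,vg_r$ lie in distinct $F$-orbits. For $x$ uniform in $D_{j,n}$, the $r$ configurations
$$f\mapsto(\Pi_vx)(g_a\iota_j(f)),\qquad 1\le a\le r,$$
are thus independent, each with law $\mu_{D_n}$.

Under $\mu_{Y_j}$, the corresponding configurations are independent, each with law $\mu_{Y_*}$. Every finite subset of $\Gamma$ meets only finitely many cosets, and $\mu_{D_n}\to\mu_{Y_*}$. So the spaces $D_{j,n}$ model $Y_j$. ∎

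### The approximations

For $k\in\{0,1,2,\dots,\infty\}$, let $N_{k,n}$ be the subgroup given by Lemma 5.1 for $J=n$, $S=S_n$ and
$$K_j=\begin{cases}K_n^1,&j\le k,\\ K_n^0,&j>k.\end{cases}$$
Put $V_{k,n}=\Gamma/N_{k,n}$. By property 2 of that lemma, $(V_{k,n})_n$ is a sofic approximation. Lemma 6.1 applies to it for every $j$, with $e=1$ when $j\le k$ and $e=0$ when $j>k$.

**Proof of Theorem A.** Take $\varepsilon=1/2$, so that $0<\theta<\infty$, and let $\mathbf Y=\prod_{j\ge1}Y_j$. By Lemmas 2.1 and 6.1, its Haar measure is mixing, and both entropies along $(V_{k,n})_n$ equal $k\theta$. The choice $k=\infty$ gives $t=\infty$.

For $t<\infty$, choose an integer $k\ge1$ and $\lambda\in[0,1]$ with $t=\lambda k\theta$. Let $V_n$ be the disjoint union of
$$\lfloor\lambda n\rfloor\,|V_{0,n}|\ \text{ copies of }V_{k,n}\qquad\text{and}\qquad(n-\lfloor\lambda n\rfloor)\,|V_{k,n}|\ \text{ copies of }V_{0,n}.$$
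Then $(V_n)$ is a sofic approximation, and the proportion of points in copies of the first kind tends to $\lambda$.

For each $j$, take the direct sum, over all the copies, of the subspaces given by Lemma 6.1. These sums model $Y_j$, because the convergence in the definition of modelling is uniform in the base point. Their normalized logarithmic sizes, and the numbers $\rho_{X_j}(V_n)$, tend to $\lambda\theta$ for $j\le k$ and to $0$ for $j>k$. By Lemma 2.1, both entropies of $\mathbf Y$ along $(V_n)$ equal $\lambda k\theta=t$. ∎

**Proof of Theorem B.** Put $Y=Y_1$. For $e\in\{0,1\}$, let $\Sigma_e$ be the sequence
$$N_n^e=N_{e,1}\cap\dots\cap N_{e,n}.$$
It is a residual chain, by property 2 of Lemma 5.1. Since the $K_n^e$ decrease, we have $\iota_1^{-1}(N_n^e)=K_n^e$. Property 3 passes from $N_{e,n}$ to its subgroup $N_n^e$. Lemmas 6.1 and 2.1 now give
$$h_{\Sigma_e}(\mu_Y)=h^{\rm top}_{\Sigma_e}(Y)=e\theta,$$
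and $\theta\ge(1-\varepsilon)\log|A|$. ∎

**Proof of Corollary C.** The full shift $\mathbb F_p^\Gamma$ is a mixing linear subshift of finite type. Along any residual chain it is modelled by the full spaces $\mathbb F_p^{V_n}$. By Lemma 2.1, $Y'$ is mixing and both of its entropies along $\Sigma_e$ equal $e\theta+\log p$. The action is essentially free because it has a nontrivial Bernoulli factor.

Sofic entropy is at most the Shannon entropy of any generating partition [B1], and the Rokhlin entropy of an ergodic action is the infimum of these Shannon entropies. So the Rokhlin entropy of $Y'$ is at least $\theta+\log p$. This is strictly larger than $h_{\Sigma_0}(\mu_{Y'})=\log p$. ∎

**Proof of Theorem D.** Let $\psi:A^\Gamma\to B$ define the finite-type subshift $X_1$. Choose bases of $A$ and $B$, and put $\ell=\dim_{\mathbb F_p}A$ and $\ell'=\dim_{\mathbb F_p}B$.

On $\mathbb F_p[\Gamma/N]$, the operator $x\mapsto(v\mapsto x(vg))$ is right multiplication by $g^{-1}$. Since $\psi$ depends on finitely many coordinates, the maps $\psi_{\Gamma/N}$ are all right multiplication by one fixed $\ell\times\ell'$ matrix $\alpha$ over $\mathbb F_p[\Gamma]$.

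The normalized kernel dimension is $\rho_{X_1}(\Gamma/N)/\log p$. By Lemma 6.1, it tends to $0$ along $\Sigma_0$, and to $\theta/\log p\ge(1-\varepsilon)\ell$ along $\Sigma_1$. ∎
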